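\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\def\cN{{\mathcal N}} \def\cO{{\mathcal O}} \def\cX{{\mathcal X}}
\def\cM{{\mathcal M}} \def\cL{{\mathcal L}}

\begin{document}

\title{Subexponential Mordell--Lang estimates for tori over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of characteristic zero. We prove, for every $n$, that the non-degenerate solutions of $a_1x_1+\dots+a_nx_n=1$ in a subgroup of $(K^*)^n$ of rank $r$ fall into at most $\exp(Cr^{1-c})$ classes modulo constants. Here $c>0$ depends only on $n$, and $C$ only on $n$ and the genus of $K$. A bound of this shape had been conjectured for arbitrary multiplicative groups, and was recently shown to fail for groups of algebraic numbers of growing degree.

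We deduce a Mordell--Lang estimate of the same shape for subvarieties of tori of any dimension. In particular, over any fixed finitely generated extension of $\bar{\mathbb Q}$, the number of transcendental lattice points considered by Buium, Hrushovski--Pillay and Binyamini grows subexponentially with the rank in the toric case.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the equation
\begin{equation}\label{eq:unit}
  a_1x_1+\dots+a_nx_n=1
\end{equation}
has finitely many solutions in a multiplicative group of finite rank $r$, once the \emph{degenerate} ones, having a vanishing subsum, are discarded. The Mordell--Lang theorem for tori reduces to this statement. Evertse, Schlickewei and Schmidt \cite{ess} bounded the number of solutions by $\exp(C(r+1))$ with $C$ depending only on $n$, and Amoroso and Viada \cite{av} improved the constant.

This paper is concerned with transcendental solutions, and with the following question: \emph{can the number of transcendental points of a group of rank $r$ on a subvariety of a torus be bounded by less than an exponential function of $r$?}

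Following Buium \cite{buium}, such points are usually counted by enclosing the group in the solution set of a differential equation of order about $r$, and then applying a Bezout theorem. In this way Hrushovski and Pillay \cite{hp} obtained a bound doubly exponential in $r$. Binyamini's Bezout theorem for differential fields \cite{bin} reduces it to $\exp(O(r^2\log r))$ for a fixed variety, with the natural dependence on the degree. For the equation~\eqref{eq:unit}, Evertse and Zannier \cite{ez} proved the exponential bound recalled in Theorem~\ref{thm:ez}. The bounds for $S$-units in a fixed function field \cite{eg,mueller} are exponential in $\#S$, and the uniform Mordell--Lang theorem \cite{hly} is exponential in the rank. An exponential is what Bezout's theorem naturally produces in $r$ variables.

It had been conjectured that the bound of \cite{ess} can be improved, perhaps to $\exp(Cr^{1-c})$ (see \cite[Section~6]{bssz}). Bloom, Sawin, Schildkraut and Zhelezov \cite{bssz} disproved this for large $n$ by means of number fields of growing degree, and noted that an improvement remains possible inside a fixed field such as $\mathbb Q$.

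Our principal result is that the bound $\exp(Cr^{1-c})$ holds, modulo constants and for every $n$, in every function field of characteristic zero. In \S\ref{sec:app} we derive bounds of the same shape for two further problems:
\begin{enumerate}
\item[i.] the number of special subsets required in the Mordell--Lang theorem for an arbitrary subvariety of a torus over a function field;
\item[ii.] the number of transcendental lattice points on subvarieties of tori, as in \cite{hp} and \cite[Section~5.1]{bin}.
\end{enumerate}

Unlike the estimates of \cite{hp,bin,ez}, ours involve the field, through its genus. They remain subexponential when the genus is as large as $r^{1-\varepsilon}$, but we do not know whether the genus can be removed altogether. Our exponent $c$ is small, and in (i) and (ii) it also depends on the degree of the variety.

\subsection{Setup and notations}

Let $k$ be an algebraically closed field of characteristic zero, and let $K$ be the function field of a smooth projective curve of genus $g$ over $k$. Put $T=\mathbb G_m^n$ with $n\ge2$. The \emph{rank} of a subgroup $\Gamma\subset T(K)$ will always mean the rank of its image in $T(K)/T(k)$. Throughout, $r$ is a positive integer.

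For $y\in K^n$ and $I\subset\{1,\dots,n\}$, let $y_I$ be obtained from $y$ by setting the coordinates outside $I$ to zero. Let $E\subset K^n$ be a linear subspace. A point $x\in E\cap T(K)$ is \emph{non-degenerate} if $x_I\notin E$ for every proper non-empty $I$. It is then non-degenerate in every subspace of $E$ containing it. Two points are \emph{equivalent} if their quotient lies in $K^*\cdot T(k)$. We write $\cN(E,\Gamma)$ for the number of classes of non-degenerate points in $E\cap\Gamma$.

\begin{Ex}
Let $K=k(t)$, and let $\Gamma_0\subset K^*$ be generated by $k^*$ and $t-\alpha_1,\dots,t-\alpha_s$, for distinct $\alpha_i\in k$. Any three of these polynomials satisfy a linear relation with coefficients in $k^*$. For $E=\{y_1+y_2+y_3=0\}$ we thus have $\cN(E,\Gamma_0^3)\ge s(s-1)(s-2)$.
\end{Ex}

The earlier result closest to ours is the following. It holds for any transcendental extension $K$ of $k$.

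\begin{Thm}[\cite{ez}]\label{thm:ez}
Let $a_1,\dots,a_n\in K^*$ and let $\Gamma\subset T(K)$ have rank $r$. The non-degenerate solutions of~\eqref{eq:unit} in $\Gamma$ lie in at most $\sum_{i=2}^{n+1}\binom i2^r-n+1$ cosets of $T(k)$.
\end{Thm}

\subsection{Statement of our results}

\begin{Thm}\label{thm:main}
Let $0<\varepsilon\le1/2$. For every subspace $E\subset K^n$ and every $\Gamma\subset T(K)$ of rank at most $r$,
\[
  \log\cN(E,\Gamma)\le C\,(r^{1-c\varepsilon}+g\,r^{\varepsilon}),
\]
where $c>0$ depends only on $n$, and $C$ only on $n$ and $\varepsilon$.
\end{Thm}

No height enters this estimate, and neither does the number of zeros and poles of the elements of $\Gamma$. Taking the hyperplane $y_0=\sum a_iy_i$ and the group $\{1\}\times\Gamma$, we obtain the counterpart of Theorem~\ref{thm:ez}.

\begin{Cor}\label{cor:unit}
Let $a_1,\dots,a_n\in K^*$ and let $\Gamma\subset T(K)$ have rank at most $r$. The non-degenerate solutions of~\eqref{eq:unit} in $\Gamma$ lie in at most
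\begin{equation}\label{eq:bound}
  \exp\big(C(g+1)r^{1-c}\big)
\end{equation}
cosets of $T(k)$, where $C,c>0$ depend only on $n$. For solutions in $S$-units one may take $r=n\cdot\#S$.
\end{Cor}

The statements for fields of higher transcendence degree, division groups and non-linear varieties are Proposition~\ref{prop:fg} and Theorems~\ref{thm:ml} and~\ref{thm:hp}.

\subsection{Elementary constructions}\label{sec:elem}

Until \S\ref{sec:app}, the letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $n$, which may change from line to line.

For a place $v$ of $K$ let $\cO_v$ be its local ring and $\tau_v$ a uniformizer. The height of a non-zero vector $y$ is $h(y)=-\sum_v\min_iv(y_i)$. The height $h(F)$ of a subspace is the height of its Pl\"ucker vector $(p_I)$. For $x\in T(K)$ put
\[
  |x|_v=\sum_i|v(x_i)|,\qquad \|x\|=\sum_v|x|_v .
\]
We call $x$ \emph{normalized} if $x_1=1$. For such $x$, and for non-zero vectors $y_i$,
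\begin{equation}\label{eq:heights}
\begin{gathered}
  h(x)\le\|x\|\le2nh(x),\qquad |h(xF)-h(F)|\le\|x\|,\\
  h(\langle y_1,\dots,y_m\rangle)\le h(y_1)+\dots+h(y_m).
\end{gathered}
\end{equation}

Given a place $\infty$, let $A$ be the ring of functions regular elsewhere. Put $\deg f=-v_\infty(f)$ and $A_j=\{f\in A:\deg f\le j\}$. The degree of a vector is the largest degree of its coordinates. By Riemann--Roch, $j+1-g\le\dim A_j\le j+1$ for $j\ge0$, and there is a non-zero vector field $\partial$ which is regular apart from a pole of order at most $3g$ at $\infty$. This makes $K$ a differential field with constants $k$, and
\begin{equation}\label{eq:der}
  \partial\cO_v\subset\cO_v\quad(v\ne\infty),\qquad \deg\partial f\le\deg f+\kappa,\qquad \kappa:=3g+1 .
\end{equation}
The non-vanishing of Wronskians will be used in the following form.

\begin{Fact}\label{fact:wr}
Let $U\subset K$ be a $k$-space of dimension at most $N$. For all but finitely many places $P$, the map $f\mapsto(f(P),\dots,\partial^{N-1}f(P))$ is defined and injective on $U$.
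\end{Fact}

A subspace with a non-degenerate point detects translations, in the following sense.

\begin{Lem}\label{lem:pi}
To every subspace $F$ with a non-degenerate point one can attach $\pi(F)\in T(K)$ so that, for all normalized $x$,
\[
  \pi(xF)=x\,\pi(F),\qquad \|\pi(F)\|\le2n^2h(F).
\]
The coordinates of $\pi(F)$ are Laurent monomials in the non-zero Pl\"ucker coordinates of $F$, and these monomials depend only on which Pl\"ucker coordinates vanish.
\end{Lem}
\begin{proof}
Join $i$ and $j$ if $p_{I\cup i}$ and $p_{I\cup j}$ are both non-zero for some $I$. Each vector in the reduced echelon basis of $F$ is supported in one component of this graph. Hence $y_J\in F$ for every $y\in F$ and every component $J$, and the graph must be connected.

The ratio $p_{I\cup i}/p_{I\cup j}$ has at most $h(F)$ poles, and is multiplied by $x_i/x_j$ when $F$ is replaced by $xF$. Let $\pi_i(F)$ be the product of such ratios along a simple path from $i$ to $1$.
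\end{proof}

The Wronskian argument of Brownawell--Masser \cite{bm} and Voloch \cite{vol} places all the solutions in a $k$-space of polynomial dimension.

\begin{Lem}\label{lem:X}
Let $Z$ be a set of normalized non-degenerate points of $E$, and let $d\ge\max(1,h(E))$. Suppose that there are $r$ elements of $T(K)$ of norm at most $d$ which, together with $T(k)$, generate a group containing a positive power of each point of $Z$.

Then there is a $k$-subspace $\cX\subset E$ of dimension at most $(r+1)^C$ containing a non-zero multiple of each $x\in Z$. The poles of its elements are bounded by an effective divisor $D$ with $\deg D\le C(rd+g)$. In particular $h(x)\le C(rd+g)$ for $x\in Z$.
\end{Lem}
\begin{proof}
Scale the Pl\"ucker vector of $E$ so that one coordinate is $1$. Then $E$ is defined by linear forms with coefficients among $0,\pm p_I$. Let $V$ be the $k$-span of the $\partial f/f$, where $f$ is a non-zero $p_I$ or a coordinate of one of the $r$ given elements. Let $U$ be the $k$-span of the products of at most $n^2$ factors, each of the form $p_I^{\pm1}$ or $\partial^j\omega$ with $\omega\in V$ and $j<n$. Then $\dim U\le(r+1)^C$, and the poles of $U$ are bounded by a divisor of degree $O(rd+g)$.

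Fix $x\in Z$. For each defining form $\sum a_iy_i$, consider the minimal sets $J$ of indices with $a_i\neq0$ for which the terms $a_ix_i$, $i\in J$, are linearly dependent over $k$. Differentiate such a dependence $\#J-2$ times and apply Cramer's rule. For $i,j\in J$ this expresses $a_ix_i/a_jx_j$, up to a constant, as a ratio of two non-zero determinants with entries $\partial^l(a_sx_s)/(a_sx_s)$. The logarithmic derivatives of the terms lie in $V$, so $x_i/x_j$ is a ratio of two elements of $U$.

Join $i$ and $j$ if they lie in a common set $J$. Every linear relation is a combination of minimal ones, so for each component $I$ of this graph $x_I$ satisfies all the defining forms. The graph is therefore connected. Clearing denominators along a spanning tree, we find a multiple of $x$ whose coordinates are products of $n-1$ elements of $U$. Take for $\cX$ the set of vectors in $E$ with coordinates in the span of these products.
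\end{proof}

\subsection{Overview of the proof}

\subsubsection{The reduction of dimension}
The main task is to bound a set $Z$ of solutions whose mutual distances are all comparable to one number $d$. We fix a parameter $L$, eventually a small power of $r$. We attach to each $x\in Z$ a subspace $F_x\ni x$ taken from an algebraic family with only $L^{O(1)}$ parameters. If the height of $x^{-1}F_x$ is small, then $F_x$ nearly determines $x$, and we can count in the parameter space. Otherwise we construct a hyperplane through $x$ cutting $F_x$ properly, whose coefficients satisfy differential equations of order $L^{O(1)}$. This gives a new family of smaller subspaces.

\subsubsection{An auxiliary differential polynomial}
After splitting $Z$ into $\exp(O(r/L))$ parts, we may approximate the valuations of its points by members of short lists. We then build a single differential polynomial $Q$ satisfying a divisibility condition for every member of every list. This is possible because most monomials have nearly the same degree in each unknown, which makes each condition cheap. A gap between successive minima then forces $Q$ to vanish on the required hyperplane.

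\subsubsection{Sources of the method}
Interpolation with derivatives whose values are not prescribed, in a space of monomials where local conditions are cheap, is due to Brakensiek, Chen, Putterman, Zhang and Zheng \cite{bcpzz}, who introduced it for list decoding. A version for vectors, giving a relation on an entire linear span, appears in \cite{rs}. The passage from a differential equation to finitely many parameters follows Kopparty \cite{kop}. The concentration of degrees goes back to Demailly's work on jet differentials \cite{dem}; see \cite[Section~1.4]{ghx} for its recent diophantine uses. The use of a gap between successive minima is modelled on Schmidt's subspace theorem. The covering lemma is from \cite{blm}, and the sampling argument in Lemma~\ref{lem:terminal} is Dudley's \cite{dud}. Our main contribution is the reduction of dimension in \S\ref{sec:fam}, which works in any number of variables and yields a count independent of all heights.

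\section{Balanced differential polynomials}\label{sec:bal}

\subsection{The choice of monomials}

Consider monomials in the variables $y_i^{(j)}$ for $1\le i\le n$ and $j\ge0$. We write $\beta_i$ for the number of factors which are derivatives of $y_i$, including $y_i$ itself. The \emph{degree} of a monomial is $\sum\beta_i$, and its \emph{weight} is the sum of the orders of its factors.

Let $0<\delta<1/4$ and $u\ge3$, and put $b=u\log u$. For integers $B,W\ge0$, let $\cM$ be the set of monomials of degree $B$ and weight at most $W$, and put $\rho=\#\cM$. A monomial in $\cM$ is \emph{balanced} if its weight exceeds $W-\delta b$ and $|\beta_i-b|\le\delta b$ for all $i$. It is \emph{deficient} if $\beta_i<(1-\delta)b$ for some $i$.

The following is a form of the Erd\H os--Lehner law \cite{el} for the number of parts of a partition.

\begin{Lem}\label{lem:mon}
There are $B$ and $W\le Cu^2$ such that at most $Cu^{-\delta}\rho$ monomials of $\cM$ are unbalanced, and at most $C\exp(-u^\delta/3)\rho$ are deficient.
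\end{Lem}
\begin{proof}
Put $q=e^{-1/u}$, so that $q^b=1/u$. Choose the exponents of the $y_i^{(j)}$ independently, the value $a$ having probability proportional to $q^{(j+1)a}$. Almost surely this defines a monomial. Choose independently an integer $\sigma\ge0$ with probability proportional to $q^\sigma$. Let $B$ be the degree of the monomial and $W$ its weight plus $\sigma$. Each outcome has probability proportional to $q^{B+W}$. Given $(B,W)$, the monomial is therefore uniformly distributed in $\cM$.

Regard $y_i^{(j)}$ as a part of size $j+1$. Then $\beta_i$ is the number of parts of a random partition $\lambda$ having probability proportional to $q^{|\lambda|}$. By conjugation, $\beta_i$ has the law of the largest part. The sizes $j\ge1$ occur independently with probabilities $q^j$, so for $s>0$
\[
  \Pr(\beta_i>s)\le\sum_{j>s}q^j\le2uq^s,\qquad
  \Pr(\beta_i<s)=\prod_{j\ge s}(1-q^j)\le\exp(-uq^s/3).
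\]
Use these with $s=(1+\delta)b$ and $s=(1-\delta)b$ respectively, and note that $\Pr(\sigma\ge\delta b)\le u^{-\delta}$. The expected proportions of unbalanced and of deficient monomials are thus $O(u^{-\delta})$ and $O(\exp(-u^\delta/3))$. The expectation of $W$ is at most $u+n\sum_{j\ge1}j/(e^{j/u}-1)=O(u^2)$. By Markov's inequality, for some $(B,W)$ each of the three quantities is at most four times its expectation.
\end{proof}

\subsection{The cost of a local condition}

Fix $B,W$ as in Lemma~\ref{lem:mon} and put $M=\lfloor(1-2\delta)b\rfloor$. The $K$-span of $\cM$ is stable under $K$-linear substitutions of the unknowns. For $v\ne\infty$, the $\cO_v$-span $R_v$ of $\cM$ is stable under $\cO_v$-linear substitutions, by~\eqref{eq:der}.

\begin{Lem}\label{lem:local}
Let $v\ne\infty$, let $a\in\mathbb Z_{\ge0}^n$, and write $|a|=\sum a_i$. The condition
\begin{equation}\label{eq:local}
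  Q(\tau_v^{a_1}y_1,\dots,\tau_v^{a_n}y_n)\in\tau_v^{M|a|}R_v
\end{equation}
defines a $k$-subspace of $R_v$ of codimension at most $Cu^{-\delta}\rho\,b\,|a|$.
\end{Lem}
\begin{proof}
Write $\tau=\tau_v$, and let $\psi_i:R_v\to R_v$ be the substitution $y_i\mapsto\tau y_i$. It sends $y_i^{(j)}$ to $\tau y_i^{(j)}$ plus an $\cO_v$-combination of derivatives of lower order. Expand the image of a balanced monomial. A term surviving modulo $\tau^M$ uses the first summand fewer than $M$ times. It therefore lowers the order of more than $\beta_i-M\ge\delta b$ factors, and is unbalanced.

It follows that the image of $\psi_i$ in $R_v/\tau^MR_v$ lies in the submodule generated by the unbalanced monomials and their images. This submodule has dimension at most $N:=Cu^{-\delta}\rho b$ over $k$. Thus $\tau^{-M}\psi_i$ maps a subspace of $R_v$ of codimension at most $N$ into $R_v$. A composition of $|a|$ such partially defined linear maps is defined on a subspace of codimension at most $N|a|$, and on this subspace~\eqref{eq:local} holds.
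\end{proof}

\section{Constructions with families of subspaces}\label{sec:fam}

Put $\theta=1/(16n^3)$ and $\eta=\theta/(16n^2)$. In this section $L$ is an integer, sufficiently large in terms of $n$, and $d$ is a positive integer. We are given a finite set $Z$ of normalized non-degenerate points of $E$ with the following two properties, both inherited by subsets.
\begin{enumerate}
\item[(A)] There is a finite set $S$ of places, with weights $\mu_v>0$ of sum $1$, such that every $x\in Z$ satisfies $|x|_v=0$ for $v\notin S$, and
\[
  \|x\|\le d,\qquad \sum_{v\in S}|x|_v^2/\mu_v\le L^2d^2 .
\]
\item[(B)] There is a $k$-subspace $\cX\subset E$ of dimension at most $2^L$ containing a non-zero multiple of each $x\in Z$. Its poles are bounded by an effective divisor $D$ of degree at most $2^Ld$.
\end{enumerate}

Let $\nu\ge L$ be an integer. A \emph{family for $Z$ of rank $m$ and complexity $\nu$} consists of polynomial maps $\Phi_1,\dots,\Phi_m:k^\nu\to\cX$ of degree at most $2^\nu$, and of points $\xi_x\in k^\nu$ for $x\in Z$. We require the vectors $\Phi_i(\xi_x)$ to be a $K$-basis of a subspace $F_x$ containing $x$. Since $F_x\subset E$, the point $x$ is non-degenerate in $F_x$.

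\subsection{General lemmas on counting and intersections in families}

We first treat the case in which $F_x$ nearly determines $x$.

\begin{Lem}\label{lem:terminal}
Suppose that $Z$ has a family of complexity $\nu$ with $h(x^{-1}F_x)<\eta d$ for all $x\in Z$, and that $\|x/y\|\ge\theta d$ for all distinct $x,y\in Z$. Then $\log\#Z\le C\nu^2$.
\end{Lem}
\begin{proof}
We may assume $\#Z\ge3$. Let $p(\xi)=\Phi_1(\xi)\wedge\dots\wedge\Phi_m(\xi)$. By Lemma~\ref{lem:pi},
\[
  \|\pi(F_x)/x\|=\|\pi(x^{-1}F_x)\|\le\theta d/8 .
\]
For $x\ne y$, let $\Sigma_{xy}$ be the set of $v\in S$ at which some coordinate of $p(\xi_x)$ and the corresponding coordinate of $p(\xi_y)$ have different valuations, where $v(0)=+\infty$. At the other places of $S$ we have $|\pi(F_x)/\pi(F_y)|_v=0$, so these places contribute at most $\theta d/4$ to $\|x/y\|$. By Cauchy--Schwarz and (A),
\[
  \theta d/2\le\sum_{v\in\Sigma_{xy}}|x/y|_v\le2Ld\,\mu(\Sigma_{xy})^{1/2}.
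\]
Thus $\mu(\Sigma_{xy})\ge\theta^2/(16L^2)$. Sampling places independently according to $\mu$, we find a set $S'$ of $O(L^2\log\#Z)$ places meeting every $\Sigma_{xy}$.

Each coordinate of $p(\xi)$ is a polynomial map of degree at most $n2^\nu$ into a $k$-subspace of $K$ of dimension at most $2^{n\nu}$. For each $v\in S'$, expand it in a basis of this subspace whose members have distinct valuations at $v$. Its valuation is then determined by which coefficients vanish. We obtain at most $2^{C\nu}\log\#Z$ polynomials on $k^\nu$ whose zero patterns distinguish all the points $\xi_x$.

By \cite{rbg}, $s$ polynomials of degree at most $\Delta$ in $\nu$ variables have at most $\binom{s\Delta+\nu}{\nu}\le(s\Delta+1)^\nu$ zero patterns. Hence $\#Z\le(2^{C\nu}\log\#Z)^\nu$, and the claim follows.
\end{proof}

Next we show that the hyperplanes contained in one differential hypersurface depend on few parameters.

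\begin{Lem}\label{lem:cut}
Suppose that $Z$ has a family of rank $m$ and complexity $\nu$. Let $Q$ be a non-zero differential polynomial over $K$ in $n$ unknowns, of degree at most $B$ and order at most $W$. Suppose that for each $x\in Z$ it vanishes on a hyperplane $H_x\subset K^n$ with $x\in H_x$ and $F_x\not\subset H_x$.

Then some subset of $Z$ of size at least $\#Z/(nB^n2^\nu)$ has a family of rank less than $m$ and complexity $O(\nu+B+W)$.
\end{Lem}
\begin{proof}
In generic constant coordinates, each $H_x$ is the kernel of a form $\ell_x(y)=y_n-\sum_{i<n}c_{x,i}y_i$. Since $K$ contains non-constants, no non-zero differential polynomial vanishes identically on $K$. We can therefore choose a basis $\zeta_1,\dots,\zeta_{n-1}$ of $K^{n-1}$ such that each $Q(\zeta_j,Y)$ is a non-zero differential polynomial in one unknown $Y$. It has the root $f_{x,j}:=c_x\cdot\zeta_j$, and $c_x$ is a fixed $K$-linear function of $(f_{x,j})_j$.

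Starting with $Q(\zeta_j,Y)$, repeatedly take the separant, that is, the partial derivative with respect to the highest derivative present. Within $B$ steps we reach a non-zero element of $K$. So $f_{x,j}$ is a root of some member $Q_j$ of this sequence and not of its separant $\sigma_j$. At the cost of a factor $B^n$ we may assume that the $Q_j$ do not depend on $x$.

Let $o_j\le W$ be the order of $Q_j$. Differentiating $Q_j(f)=0$, one sees by induction on $i\ge1$ that $\sigma_j(f)^{2i-1}\partial^{o_j+i}f$ is a fixed polynomial over $K$ of degree at most $2iB$ in $f,\dots,\partial^{o_j}f$. Put $N=\dim\cX$ and $\sigma_x=\prod_j\sigma_j(f_{x,j})$. By the Leibniz rule, for $y$ in a basis of $\cX$ and $0\le i<N$, the function
\[
  \sigma_x^{2N}\,\partial^i\big(\ell_x(y)\big)
\]
is a polynomial of degree $O(NB)$ in the $\partial^lf_{x,j}$ with $l\le W$. The coefficients of this polynomial lie in $K$ and do not depend on $x$.

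Evaluate these identities at a place where all the functions involved are regular, no $\sigma_x$ vanishes, and Fact~\ref{fact:wr} holds for each space $\ell_x(\cX)$. Let $\xi'_x$ be the tuple of values of the $\partial^lf_{x,j}$ there. We obtain a system of linear equations on $\cX$, polynomial in $\xi'$, whose solution space at $\xi'_x$ is $\cX\cap H_x$. Add the $k$-linear equations expressing $y\wedge\Phi_1(\xi)\wedge\dots\wedge\Phi_m(\xi)=0$. The result is a matrix $\Theta(\xi,\xi')$ with $N$ columns and entries of degree $O(B2^\nu)$, such that
\[
  \ker\Theta(\xi_x,\xi'_x)=\cX_x:=\cX\cap F_x\cap H_x .
\]
The $K$-span of $\cX_x$ contains $x$ and has dimension $m'<m$.

At the cost of a factor $nN$, we may assume that $m'$ and the rank of $\Theta(\xi_x,\xi'_x)$ do not depend on $x$. After generic constant row and column operations, one minor of that size is non-zero for all $x$. Cramer's rule gives polynomial vectors of degree $O(B4^\nu)$ which specialize to a $k$-basis of each $\cX_x$. Then $m'$ generic constant combinations of them specialize to a $K$-basis of each $K\cX_x$. This is the required family, with at most $\nu+n(W+1)$ parameters.
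\end{proof}

\subsection{Hyperplanes and reduction of dimension}

The next proposition supplies the hyperplanes for Lemma~\ref{lem:cut}, and is the heart of the proof.

\begin{Prop}\label{prop:hyp}
There is a constant $C_1$, depending only on $n$, with the following property. Suppose that $Z$ has a family of rank $m$ and complexity $\nu$, that $d\ge(g+1)\nu^{C_1}$, and that $h(x^{-1}F_x)\ge\eta d$ for all $x\in Z$.

Then, for a suitable choice of $\partial$, there is a non-zero differential polynomial $Q$ of degree and order at most $\nu^{C_1}$ which, for each $x\in Z$, vanishes on a hyperplane $H_x$ with $x\in H_x$ and $F_x\not\subset H_x$.
\end{Prop}
\begin{proof}
Choose $\infty\notin S$, and take $A$ and $\partial$ as in \S\ref{sec:elem}. The number $\delta$ will be fixed in Step~5, in terms of $n$ alone. In this proof the implied constants do not depend on $\delta$, while the lower bound for $L$ may.

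Put $u=\nu^{\lceil8n/\delta\rceil}$ and $C_1=3\lceil8n/\delta\rceil$, so that $u^\delta\ge\nu^{8n}$ and $d\ge(g+1)u^3$. Take $b,B,W,\rho,M$ as in \S\ref{sec:bal}. For large $L$ most monomials are balanced, we have $B,W\le u^3$, and
\begin{equation}\label{eq:sizes}
\begin{gathered}
  B=nb+O(\delta b),\qquad M=b+O(\delta b),\\
  1/L\le\delta,\qquad g\le\delta d,\qquad \kappa W\le\delta bd .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 1: successive minima.}
Put $F'_x=x^{-1}F_x$ and $j_0=\lfloor\eta d/n\rfloor$, so that $\dim A_{j_0}^n\le d$. For each $x$ fix linear forms $\lambda$ defining $F'_x$. Choose a place $P\notin S\cup\{\infty\}$ where their coefficients are regular and where Fact~\ref{fact:wr} holds, with $N=d$, for all the spaces $\lambda(A_{j_0}^n)$. Define
\[
  \Lambda_x=A^n\cap(F'_x+\tau_P^d\cO_P^n).
\]
This has codimension at most $(n-m)d$ in $A^n$. By the choice of $P$, every vector of $\Lambda_x$ of degree at most $j_0$ lies in $F'_x$.

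We suppress $x$ from the notation that follows. Let $e_1=(1,\dots,1)\in\Lambda_x$, and let $e_i\in\Lambda_x$ have least degree among the vectors independent of $e_1,\dots,e_{i-1}$ over $K$. Write $0=d_1\le\dots\le d_n$ for the degrees.

Vectors whose leading coefficients at $\infty$ are independent over $k$ are independent over $K$. Hence $\dim(\Lambda_x\cap A_j^n)$ exceeds $\dim(\Lambda_x\cap A_{j-1}^n)$ by at most $\#\{i:d_i\le j\}$. For large $j$ this gives
\[
  n(j+1-g)-(n-m)d\le\dim(\Lambda_x\cap A_j^n)\le\sum_i(j+1-d_i),
\]
and consequently
\begin{equation}\label{eq:mink}
  d_1+\dots+d_n\le(n-m)d+ng .
\end{equation}
If $d_m\le j_0$, then $e_1,\dots,e_m$ span $F'_x$ and $h(F'_x)\le d_2+\dots+d_m<\eta d$, contrary to the hypothesis. So $d_m>\eta d/n$, and there is an index $s$ with
\begin{equation}\label{eq:gap}
  1\le s<m,\qquad d_{s+1}-d_s\ge\eta d/n^2 .
\end{equation}

Put $G_i=\langle xe_1,\dots,xe_i\rangle$. Choose a basis $w_1,\dots,w_n$ of $k^n$, and let $V_i$ be the $K$-span of $w_{i+1},\dots,w_n$. Since $Z$ is finite, a generic choice gives
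\[
  G_i\oplus V_i=K^n,\qquad F_x\oplus V_m=K^n
\]
for all $i$ and all $x$. Let $\tilde y_1,\dots,\tilde y_n$ be the coordinates dual to $w_1,\dots,w_n$.

\medskip\noindent\emph{Step 2: rounding the valuations.}
For $v\in S$ define $a_v(x)\in\mathbb Z_{\ge0}^n$ by $a_{v,i}(x)=v(x_i)-\min_jv(x_j)$. Then $a_{v,i}(x)\le|x|_v$ and $\sum_v|a_v(x)|=nh(x)$. Let $\cL_v$ be the set of vectors whose entries are multiples of $\lceil\mu_vd/L\rceil$ lying in $[0,L^3\mu_vd]$. We have
\begin{equation}\label{eq:lists}
  \sum_{v\in S}\sum_{a\in\cL_v}|a|\le(L^4+1)^n\,nL^3d\le L^{7n}d .
\end{equation}

If $|x|_v\le L^3\mu_vd$, round $a_v(x)$ down to $\hat a_v(x)\in\cL_v$. Each entry loses at most $\mu_vd/L$. At the remaining places put $\hat a_v(x)=0$. By (A), the sum of $|x|_v$ over these places is at most $d/L$. Therefore
\begin{equation}\label{eq:round}
  \sum_{v\in S}|\hat a_v(x)|\ge nh(x)-2nd/L .
\end{equation}

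\medskip\noindent\emph{Step 3: construction of $Q$.}
We look for $Q$ among the combinations of balanced monomials in the coordinates $\tilde y$, with coefficients in $A_J$, where $J=\lfloor\delta bd\rfloor$. These form a $k$-space of dimension at least $\rho\delta bd/2$, contained in $R_v$ for every $v\ne\infty$. We impose two sets of linear conditions.
\begin{enumerate}
\item[(a)] In the original coordinates $y$, condition~\eqref{eq:local} holds for all $v\in S$ and all $a\in\cL_v$.
\item[(b)] With $\xi$ a tuple of constant indeterminates, no deficient monomial in $z$ occurs in
\[
  Q\Big(\sum_{i\le m}z_i\Phi_i(\xi)+\sum_{i>m}z_iw_i\Big).
\]
\end{enumerate}
By Lemma~\ref{lem:local} and~\eqref{eq:lists}, the number of conditions in (a) is $O(u^{-\delta}\rho bL^{7n}d)=O(\rho bd/L)$.

In (b), the coefficient of a monomial is a polynomial in $\xi$ of degree at most $2^\nu B$. Its own coefficients are functions with poles bounded by $(B+W)D+(J+\kappa W)\infty$, a divisor of degree $O(u^22^\nu d)$. The number of conditions in (b) is therefore
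\[
  O\big(\exp(-u^\delta/3)\,\rho\,(2^\nu B+1)^\nu\,u^22^\nu d\big).
\]
As $u^\delta\ge\nu^{8n}$, this is less than $\rho d$ when $L$ is large. There are thus fewer conditions than unknowns, and we fix a solution $Q\ne0$.

Specialize (b) at $\xi_x$. In linear coordinates $z$ for which $F_x=\{z_{m+1}=\dots=z_n=0\}$, every monomial of $Q$ then satisfies
\begin{equation}\label{eq:order}
  \beta_{m+1}+\dots+\beta_n\ge(n-m)(1-\delta)b .
\end{equation}
This property is the same for all such coordinates, since the last $n-m$ of them always span the same space of forms.

\medskip\noindent\emph{Step 4: counting zeros and poles.}
Fix $x\in Z$ and write $h=h(x)\le d$. By Riemann--Roch there is a non-zero $f\in A$ with $fx\in A^n$ and $\deg(fx)\le h+g$. Consider
\[
  Q\big(fx\,(z_1e_1+\dots+z_ne_n)\big).
\]
Let $\varphi\in A$ be a non-zero coefficient of this polynomial, belonging to a monomial with degrees $\beta_1,\dots,\beta_n$. By~\eqref{eq:der},
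\begin{equation}\label{eq:poles}
  \deg\varphi\le J+B(h+g)+\sum_i\beta_id_i+\kappa W .
\end{equation}

At $v\in S$ we have $v(fx_i)\ge a_{v,i}(x)\ge\hat a_{v,i}(x)$. Our polynomial is therefore obtained by an $\cO_v$-linear substitution from the left side of~\eqref{eq:local}, with $a=\hat a_v(x)$. By (a),
\begin{equation}\label{eq:zerosS}
  v(\varphi)\ge M|\hat a_v(x)|\qquad(v\in S).
\end{equation}

At $P$, take a basis $\omega_1,\dots,\omega_n$ of $\cO_P^n$ whose first $m$ vectors span $F'_x$. The polynomial $Q(fx\sum t_i\omega_i)$ in the unknowns $t_i$ lies in $R_P$, and its monomials satisfy~\eqref{eq:order}. As all the $e_j$ lie in $\Lambda_x$, passing to the unknowns $z$ replaces each $t_i$ by a linear form over $\cO_P$, divisible by $\tau_P^d$ if $i>m$. Each differentiation lowers the valuation by at most one. Hence
\begin{equation}\label{eq:zerosP}
  v_P(\varphi)\ge(n-m)(1-\delta)bd-W .
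\end{equation}

The function $\varphi$ has exactly $\deg\varphi$ zeros. Combining \eqref{eq:poles}--\eqref{eq:zerosP} with~\eqref{eq:round}, we get
\[
  \sum_i\beta_id_i\ge(n-m)(1-\delta)bd+(nM-B)h-\frac{2nMd}L-J-Bg-(\kappa+1)W .
\]
By~\eqref{eq:sizes}, the right side equals $(n-m)bd+O(\delta bd)$. Together with~\eqref{eq:mink} this yields
\begin{equation}\label{eq:key}
  \sum_i(\beta_i-b)d_i\ge-O(\delta bd).
\end{equation}

\medskip\noindent\emph{Step 5: the hyperplane.}
Let $e'_i$ span the line $G_i\cap V_{i-1}$. Then $G_i=\langle e'_1,\dots,e'_i\rangle$ and $V_i=\langle e'_{i+1},\dots,e'_n\rangle$. Write $Q$ in the dual coordinates $z'$. Consider any monomial which occurs, with degrees $\beta_i$, and put $\gamma_i=\beta_{i+1}+\dots+\beta_n$.

The coordinate $z_i$ of Step~4 vanishes on $G_{i-1}$, so it is a combination of the $z'_j$ with $j\ge i$. Since the $d_i$ are non-decreasing, \eqref{eq:key} remains true for our monomial. On the other hand $\tilde y_i$ vanishes on $V_i$, so it is a combination of the $z'_j$ with $j\le i$. Since $Q$ involves only balanced monomials in $\tilde y$,
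\begin{equation}\label{eq:upper}
  \gamma_i\le(n-i)(1+\delta)b\qquad\text{for all }i .
\end{equation}

As $d_1=0$, summation by parts turns~\eqref{eq:key} into
\[
  \sum_{i=1}^{n-1}(d_{i+1}-d_i)\big(\gamma_i-(n-i)b\big)\ge-O(\delta bd).
\]
By \eqref{eq:upper} and~\eqref{eq:mink}, the terms with $i\ne s$ add up to at most $O(\delta bd)$. By~\eqref{eq:gap} we conclude that $\gamma_s\ge(n-s)b-O(\delta b)$. Using~\eqref{eq:upper} once more,
\[
  \beta_{s+1}=\gamma_s-\gamma_{s+1}\ge b-O(\delta b).
\]
We fix $\delta$ so small that the right side is positive. Every monomial of $Q$ then involves $z'_{s+1}$ or one of its derivatives, so $Q$ vanishes on
\[
  H_x:=\{z'_{s+1}=0\}=G_s+V_{s+1}.
\]
This hyperplane contains $x$, because $x\in G_1$. It contains $V_m$, because $s+1\le m$, and therefore cannot contain the complementary subspace $F_x$.
\end{proof}

\section{Proofs of the main estimates}

To arrange property (A) we use an entropy estimate of Bourgain, Lindenstrauss and Milman \cite{blm}. We derive the form needed here from two standard theorems.

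\begin{Lem}\label{lem:flat}
Let $\Omega$ be a non-empty finite set, and let $U\subset\mathbb R^\Omega$ be a subspace of dimension at most $r$ on which no coordinate vanishes identically. There are weights $\mu_\omega>0$ of sum $1$ such that, for every $L\ge1$, the $\ell^1$ unit ball of $U$ can be divided into at most $\exp(Cr/L)$ parts of diameter at most $L$ in the norm $(\sum a_\omega^2/\mu_\omega)^{1/2}$.
\end{Lem}
\begin{proof}
Identify $a\in U$ with the function $a_\omega/\mu_\omega$. The two norms in the statement become those of $L^1(\mu)$ and $L^2(\mu)$. By Lewis's theorem \cite{lewis}, we can choose $\mu$ so that $U$ has an $L^2(\mu)$-orthonormal basis $\phi_i$ with $\sum\phi_i^2\equiv\dim U$. A standard Gaussian vector $G$ in $U$ then satisfies $\mathbb E\|G\|_4^4\le3r^2$.

The dual Sudakov inequality \cite{pt} says that the Euclidean unit ball is covered by at most $\exp(C(\mathbb E\|G\|)^2/\lambda^2)$ balls of radius $\lambda$ in any norm, with $C$ absolute. A set of $L^2$-diameter at most $2t$ is therefore covered by $\exp(Cr/t)$ balls of $L^4$-radius $(t/2)^{3/2}$. If the set lies in the $L^1$ unit ball, the inequality $\|a\|_2\le\|a\|_1^{1/3}\|a\|_4^{2/3}$ shows that each piece has $L^2$-diameter at most $t$. Apply this successively with $t=2^jL$, for $j$ decreasing from a large value to $0$.
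\end{proof}

We can now count solutions at a single scale. From here on $L$ is an integer with $L\ge C_0\log(r+1)$, where $C_0$ is sufficiently large in terms of $n$.

\begin{Prop}\label{prop:pack}
Let $Z$ be a finite set of normalized non-degenerate points of $E$, contained in a group of rank at most $r$, and let $d$ be a positive integer. Suppose that $h(x^{-1}E)\le d$ for all $x\in Z$, and that $\theta d\le\|x/y\|\le d$ for all distinct $x,y\in Z$. Then
\[
  \log\#Z\le C\big(r/L+(g+1)L^C\big).
\]
\end{Prop}
\begin{proof}
Assume $\#Z\ge2$. The hypotheses are preserved when $Z$ and $E$ are divided by a point of $Z$, so we may assume $(1,\dots,1)\in Z$. The vectors $(v(x_i))_{v,i}$ are then distinct integer vectors of $\ell^1$-norm at most $d$, spanning a real space $U$ of dimension at most $r$. Projection to a suitable set of at most $r$ coordinates is injective on $U$, so $\#Z\le(2r+1)^d$. This settles the case $d\le(g+1)L^{C_2}$, where $C_2$ is a constant chosen below. Assume from now on that $d$ is larger.

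Apply Lemma~\ref{lem:flat} to $U$, with $\Omega$ the set of pairs $(v,i)$ on which it is supported, and to our vectors divided by $d$. Keep the largest part of $Z$, and divide it and $E$ by one of its points. We obtain a set $Z_0$ with $\#Z_0\ge\exp(-Cr/L)\#Z$. By Cauchy--Schwarz it satisfies (A) with $\mu_v=\sum_i\mu_{v,i}$. By Lemma~\ref{lem:X} it satisfies (B), since $g\le d$ and $C_0$ is large. A basis of $K\cX$ chosen from $\cX$ gives a constant family for $Z_0$, of complexity $\nu_0=L$.

Suppose that $Z_j$ has a family of complexity $\nu_j$. If at least half of its points satisfy $h(x^{-1}F_x)<\eta d$, then $\log\#Z_j\le C\nu_j^2$ by Lemma~\ref{lem:terminal}, and we stop. Otherwise apply Proposition~\ref{prop:hyp} and Lemma~\ref{lem:cut} to the remaining points. This gives a subset $Z_{j+1}$ with a family of smaller rank and complexity $\nu_{j+1}\le\nu_j^C$, such that
\[
  \log\#Z_j\le\log\#Z_{j+1}+C\nu_j .
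\]

For a family of rank one, $x^{-1}F_x$ is spanned by $(1,\dots,1)$ and has height zero. The process therefore stops within $n$ steps, and every $\nu_j$ is at most $L^C$, with $C$ independent of $C_2$. We choose $C_2$ so large that $L^{C_2}\ge\nu_j^{C_1}$ at every step, as Proposition~\ref{prop:hyp} requires. Adding up the losses gives $\log\#Z_0\le L^C$.
\end{proof}

It remains to bound the number of scales, and to treat solutions which are close to each other.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cN_m$ be the supremum of $\cN(E,\Gamma)$ over subspaces $E\subset K^n$ of dimension at most $m$ and groups of rank at most $r$. Clearly $\cN_1\le1$. We bound $\cN_m$ in terms of $\cN_{m-1}$.

Applying the homomorphism $x\mapsto x/x_1$, we may assume that $\Gamma$ consists of normalized points. Let $Z$ be a non-empty finite set of pairwise inequivalent non-degenerate points of $E\cap\Gamma$, and put $\phi(x)=h(x^{-1}E)$. Divide $Z$ and $E$ by a point of $Z$ minimizing $\phi$. Then $h(E)\le\phi(x)$ on $Z$, and Lemma~\ref{lem:pi} gives
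\begin{equation}\label{eq:phi}
  \|x\|=\|\pi(E)/\pi(x^{-1}E)\|\le4n^2\phi(x).
\end{equation}
In particular at most one point has $\phi(x)=0$. The others lie in the shells
\[
  Z(t)=\{x\in Z:t/2<\phi(x)\le t\},\qquad t=1,2,4,\dots
\]

Let $r(t)$ be the rank of the group generated by the points with $\phi\le t$. Suppose that $Z(t)$ and $Z(t')$ are non-empty, $t<t'$, and $r(t)=r(t')$. By~\eqref{eq:phi}, Lemma~\ref{lem:X} applies to $Z(t')$ with $d=4n^2t$. For $x\in Z(t')$ we get from~\eqref{eq:heights}
\[
  t'/2<\phi(x)\le h(E)+2nh(x)\le C(r+g)t .
\]
Since $r(t)$ takes at most $r+1$ values, there are $O(r\log(r+g+1))$ non-empty shells.

Fix a shell and put $d=8n^2t$. By~\eqref{eq:phi} its diameter is at most $d$. Take a maximal subset $Z'\subset Z(t)$ with mutual distances at least $\theta d$. Its size is bounded by Proposition~\ref{prop:pack}, and every point of the shell is within $\theta d$ of some $x\in Z'$. The points of $Z$ within $\theta d$ of $x$ span a proper subspace of $E$, for otherwise \eqref{eq:heights} would give $\phi(x)\le n\theta d=t/2$. They are non-degenerate in that subspace, so there are at most $\cN_{m-1}$ of them. Altogether,
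\[
  \cN_m\le1+Cr\log(r+g+1)\exp\big(C(r/L+(g+1)L^C)\big)\,\cN_{m-1}.
\]

Iterating, we obtain $\log\cN_n\le C_3(r/L+(g+1)L^{C_3})$ with $C_3\ge1$ depending only on $n$. The theorem follows, with $c=1/C_3$, on taking $L=\lceil r^{c\varepsilon}+C_0\log(r+1)\rceil$.
\end{proof}

\section{Diophantine applications}\label{sec:app}

In this section $K_0$ is a finitely generated extension of $k$, of any transcendence degree. We say that a subgroup $\Gamma\subset T(\bar K_0)$ is \emph{radical over $K_0$} if each of its elements has a positive power in $T(K_0)$. For $k=\bar{\mathbb Q}$, every subgroup of $(\mathbb C^*)^n$ of finite rational rank is radical over such a field, so this is the setting of \cite{hp,bin}.

\subsection{Finitely generated fields and division groups}

Rank, non-degeneracy and equivalence are defined over $\bar K_0$ as before.

\begin{Prop}\label{prop:fg}
There is an integer $g=g(K_0)$ such that the estimate of Theorem~\ref{thm:main} holds for all $n$, all subspaces $E\subset\bar K_0^n$ defined over $K_0$, and all groups $\Gamma$ of rank at most $r$ which are radical over $K_0$. If $K_0$ is purely transcendental over $k$, one may take $g=0$.
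\end{Prop}
\begin{proof}
We may assume that $\Gamma$ consists of normalized points. Let $x\in E\cap\Gamma$ be non-degenerate. Since $k$ contains the roots of unity, the absolute Galois group of $K_0$ acts on each $x_i$ by a character. The average of the conjugates of $x$ is therefore $x_I$, where $I=\{i:x_i\in K_0\}$. This average lies in $E$, and $1\in I$. By non-degeneracy $x\in T(K_0)$.

Let $t_1,\dots,t_m$ be a transcendence basis of $K_0$, and adjoin new indeterminates $b_1,\dots,b_m,t$. Let $k'$ be the algebraic closure of the field generated over $k$ by the $b_i$ and the $t_i-b_it$. The compositum $K=K_0k'(t)$ is finite over $k'(t)$. Let $g$ be its genus.

The derivation $\partial/\partial t+\sum b_i\,\partial/\partial t_i$ kills $k'$ and kills no element of $K_0\setminus k$. Thus $K_0\cap k'=k$, and inequivalent normalized points of $T(K_0)$ remain inequivalent for $K/k'$. Now apply Theorem~\ref{thm:main} to $K/k'$. If $K_0=k(t_1,\dots,t_m)$, then $K=k'(t)$.
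\end{proof}

\subsection{Transcendental points in subvarieties of tori}

Over a function field, the Mordell--Lang theorem describes $X\cap\Gamma$ by means of translates of subgroups and of constant subvarieties. We bound the number of these. From now on $g=g(K_0)$, the variety $X\subset T$ is defined over $K_0$ by polynomials of degree at most $d_X$, and $\Gamma$ is radical over $K_0$ and of rank at most $r$. The constants $C,c>0$ depend only on $n$ and $d_X$.

\begin{Thm}\label{thm:ml}
The set $X\cap\Gamma$ is covered by at most $\exp(C(g+1)r^{1-c})$ sets of the form
\[
  \gamma\cdot Y(k)\cdot H(\bar K_0)\subset X .
\]
Here $\gamma\in X\cap\Gamma$, the group $H\subset T$ is algebraic, and $Y\subset T$ is an $H$-invariant variety defined over $k$ by equations of degree at most $d_X$.
\end{Thm}
\begin{proof}
Let $\iota(x)$ be the vector of all monomials $x^\alpha$ of degree at most $d_X$. Then $X=\iota^{-1}(E)$ for a linear space $E$ defined over $K_0$. For $x\in X\cap\Gamma$, choose a partition of the exponents into as many blocks $I$ as possible, subject to $\iota(x)_I\in E$ for every block. Then $\iota(x)_I$ is non-degenerate in $E\cap\bar K_0^I$. Record the partition and the equivalence class of each $\iota(x)_I$. By Proposition~\ref{prop:fg}, the number of possible records is at most $\exp(C(g+1)r^{1-c})$.

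Fix a record and a point $\gamma$ having it. Let $H$ be the common kernel of the characters $y^{\alpha-\alpha'}$, with $\alpha,\alpha'$ in the same block. Let $Y(k)$ be the set of $y\in T(k)$ such that $\iota(\gamma y)_I\in E$ for every block $I$. Expanding the coefficients of these conditions in a basis of $\bar K_0$ over $k$, we obtain equations over $k$ of degree at most $d_X$. An element of $H$ acts on each block by a scalar. Hence $Y$ is $H$-invariant and $\gamma Y(k)H(\bar K_0)\subset X$.

If $x$ has the same record as $\gamma$, the characters defining $H$ take values in $k^*$ at $x/\gamma$. Since $k$ is algebraically closed, they take the same values at some $y\in T(k)$. Then $x\in\gamma yH(\bar K_0)$, and it follows that $y\in Y(k)$.
\end{proof}

We finally return to the two counting problems for tori treated in \cite[Section~5.1]{bin}.

\begin{Thm}[cf. \protect{\cite[Theorem~1.1]{hp}}]\label{thm:hp}
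\leavevmode
\begin{enumerate}
\item Suppose that $X$ is defined over $k$ and contains no product $X_1X_2$ of two positive-dimensional subvarieties of $T$. Then
\[
  \#\big[(X\cap\Gamma)\setminus X(k)\big]\le\exp\big(C(g+1)r^{1-c}\big).
\]
\item Suppose that $X$ contains no translate of a positive-dimensional subtorus, and that $\Gamma\cap T(k)=\{1\}$. Then the same bound holds for $\#(X\cap\Gamma)$.
\end{enumerate}
\end{Thm}
\begin{proof}
Under either hypothesis $X$ contains no positive-dimensional coset. Each $H$ in Theorem~\ref{thm:ml} is thus finite, and the covering sets have the form $\gamma Y(k)$. In case (2), each of them contains at most one point of $\Gamma$.

In case (1) we may discard the sets with $\gamma\in T(k)$. For the others, the smallest variety $X_1$ defined over $k$ and containing $\gamma$ has positive dimension. Since $X$ is defined over $k$, we have $X_1Y\subset X$. Hence $Y$ is finite, and by Bezout's theorem it has at most $d_X^n$ points.
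\end{proof}

In particular, let $f\in\bar{\mathbb Q}[x,y]$ be irreducible and suppose that its zero locus in the torus is not a coset, as in the problem of Bombieri discussed in \cite{hp,bin}. Take the division group of any $r$ non-zero rational functions over $\bar{\mathbb Q}$, in any number of variables. Then $f$ has at most $\exp(Cr^{1-c})$ transcendental zeros with coordinates in this group, with $C,c>0$ depending only on $\deg f$.

\end{document}
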